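\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\D}{\slashed D}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rot}{Rot}

\begin{document}

\title[Gluing and prescribing $\Z_2$-harmonic spinors]{$\Z_2$-Harmonic Spinors on 3-manifolds: Gluing, Prescribed Singular Sets, and the H\"older Exponent $1/2$}
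\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an extension theorem for $\Z_2$-harmonic spinors on 3-manifolds in which the metric is the only parameter. It yields $\Z_2$-harmonic spinors on connected sums and torus sums with no smoothness or non-degeneracy hypothesis and no perturbation of the Dirac operator, and it leaves the given solutions unchanged away from the neck. This improves the spinor gluing theorems of He and Parker. The tools are convex integration and an implicit function theorem for compactly supported deformations of a frame.

As an application, a link in a closed oriented 3-manifold is the singular set of a smooth, non-degenerate $\Z_2$-harmonic spinor for some metric if and only if it is null-homologous mod $2$. For each such link, these metrics are dense in the $C^\alpha$ topology when $\alpha\le 1/2$, and nowhere dense when $\alpha>1/2$.
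\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Taubes discovered that divergent sequences of solutions to several gauge-theoretic equations have renormalized limits which solve a Dirac equation but are defined only up to sign \cite{TaubesPSL,TaubesZero}. These limits are $\Z_2$-harmonic spinors and 1-forms. The spinors govern, for example, the non-compactness of the Seiberg--Witten equations with two spinors on a 3-manifold \cite{HW}. It is therefore natural to ask which metrics carry them and along which sets they can branch.

Doan and Walpuski proved by wall-crossing that $\Z_2$-harmonic spinors exist for some metric and auxiliary connection when $b_1>1$ \cite{DW}. He and Parker constructed examples on Seifert--fibered spaces, and showed that smooth, weakly non-degenerate solutions can be glued along connected sums and torus sums \cite[Thms. 1.3, 1.5]{HP}. They deduced that every closed oriented 3-manifold has examples, including ones branched along the $(2k,0)$-cable of any knot \cite[Cors. 1.10, 1.11]{HP}. Their gluing uses Nash--Moser theory \cite{Donaldson,Parker} (see also \cite{HPW}). It moves the singular set and adds a perturbation to the Dirac operator.

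For 1-forms, much more has since been proved by adapting Calabi's theory of intrinsically harmonic forms. Chen, He and Yan removed the regularity and non-degeneracy hypotheses from the connected sum theorem for 1-forms \cite{CHY}. Chen, He and Salm realized every link in $\R^3$ as the singular set of a 1-form \cite{CHS}, and Chen and He realized pairs of knots lying in disjoint balls of any closed oriented 3-manifold \cite{CH}. These constructions rest on the fact that the metric enters the equations for a 1-form algebraically, through the Hodge star. The spin Dirac operator also contains derivatives of the metric, so they do not carry over to spinors.

This article treats the spinor case. We glue arbitrary solutions of the unperturbed equation, determine which links occur as singular sets, and find the exact range of H\"older topologies in which the resulting metrics are dense.

\subsection{$\Z_2$-Harmonic Spinors on 3-manifolds}
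Let $Y$ be a closed, connected, oriented 3-manifold with a spin structure $\mathfrak s$. All metrics are smooth. A metric $g$ determines a spinor bundle $S=S_g$ of real rank 4. Given a closed set $\cZ\subset Y$ and a real Euclidean line bundle $\ell\to Y\setminus\cZ$, let $\D_g$ be the spin Dirac operator on $S\otimes\ell$, formed with the flat connection of $\ell$. We study smooth sections $\Phi$ of $S\otimes \ell$ such that
\begin{equation}\label{eq:Z2}
\D_g\Phi=0,\qquad \nabla\Phi\in L^2,\qquad |\Phi|\text{ extends continuously by zero over }\cZ .
\end{equation}
These conditions also make sense on an open subset of $Y$. Note that $S\otimes\ell$ is itself the spinor bundle of a spin structure $\mathfrak s\otimes\ell$ on $Y\setminus\cZ$.

\begin{defn}
A {\bf $\Z_2$-harmonic spinor} on $(Y,g)$ is a triple $(\cZ,\ell,\Phi)$ satisfying \eqref{eq:Z2}, with $Y\setminus\cZ$ connected and $\Phi\not\equiv0$. The set $\cZ$ is its {\bf singular set}. As in \cite{HP}, it is called
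\begin{enumerate}
\item[(i)] \emph{smooth} if $\cZ$ is a smoothly embedded link and $\ell$ is non-trivial on every meridian;
\item[(ii)] \emph{non-degenerate} if $|\Phi|\ge c\dist(\cdot,\cZ)^{1/2}$ for some $c>0$, and \emph{weakly non-degenerate} if this holds near $\cZ$.
\end{enumerate}
\end{defn}

\subsection{Main Results}
The first theorem says that a solution on part of $Y$ extends to all of $Y$ after a $C^{1/2}$-small change of the metric on the remaining part.

\begin{thm}\label{thm:ext}
Let $g_0$ be a metric on $Y$, and let $N\subsetneq Y$ be a compact 3-dimensional submanifold, possibly empty, with connected complement. Let $\cZ$ be a compact subset of the interior of $N$, and let $\ell$ be a Euclidean line bundle on $Y\setminus\cZ$. Suppose that $\Phi_0$ satisfies \eqref{eq:Z2} for $g_0$ on a neighborhood of $N$, and has no zeros on $\del N$.

Then for each $\e>0$ there are a metric $g$ and a solution $\Phi$ of \eqref{eq:Z2} on $(Y,g)$ such that
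\begin{enumerate}
\item[(i)] $(g,\Phi)=(g_0,\Phi_0)$ near $N$;
\item[(ii)] $\Phi$ has no zeros outside $N$;
\item[(iii)] $\|g-g_0\|_{C^{1/2}}<\e$.
\end{enumerate}
\end{thm}

To apply this to gluing, let $(\cZ_i,\ell_i,\Phi_i)$ be $\Z_2$-harmonic spinors on $(Y_i,g_i)$ for $i=1,2$. Let $K_i\subset Y_i\setminus\cZ_i$ be either two points or two knots, with open tubular neighborhoods $U_i\Subset Y_i\setminus\cZ_i$. Remove a smaller concentric neighborhood from each $U_i$, and identify the two boundaries by an orientation-reversing diffeomorphism to obtain $Y$. For points this is the connected sum. For knots we allow any gluing map under which the spin structures $\mathfrak s_i\otimes\ell_i$ match; this includes the torus sums of \cite{HP}. In either case the glued spin structure on $Y\setminus(\cZ_1\sqcup\cZ_2)$ can be written $\mathfrak s\otimes\ell$, with $\mathfrak s$ a spin structure on $Y$. For the connected sum with $\mathfrak s=\mathfrak s_1\#\mathfrak s_2$, one has $w_1(\ell)=w_1(\ell_1)+w_1(\ell_2)$.

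\begin{thm}\label{thm:sum}
For all non-zero $a_1,a_2\in\R$, the manifold $Y$ has a metric $g$ and a $\Z_2$-harmonic spinor $(\cZ_1\sqcup\cZ_2,\ell,\Phi)$ with
\[
(g,\Phi)=(g_i,a_i\Phi_i)\qquad\text{on }Y_i\setminus U_i,\quad i=1,2 .
\]
If each $\Phi_i$ has no zeros on $\del U_i$, then $\Phi$ can be taken to have no zeros on the neck, and $g$ can be taken arbitrarily $C^{1/2}$-close to any metric that equals $g_i$ near $Y_i\setminus U_i$.
\end{thm}

Nothing is assumed about the structure of $\cZ_i$ or the rate at which $\Phi_i$ vanishes. If both summands are smooth, weakly non-degenerate, or non-degenerate, then the sum can be taken to have the same property.

\begin{rem}\label{rem:B}
In \cite{HP} the summands may be harmonic for perturbed connections $\nabla+B_i$, and the perturbation on the neck is free. In that setting the conclusion of Theorem \ref{thm:sum} also holds, by a pointwise argument given in Section \ref{sec:sums}. The difficulty addressed here is to glue using the metric alone.
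\end{rem}

\subsection{Examples and Applications}
Extending an explicit local solution by Theorem \ref{thm:ext} lets us prescribe the zero set, the monodromy, and the order of vanishing.

\begin{thm}\label{thm:link}
Let $\cZ\subset Y$ be a smooth link, possibly empty, with components $\cZ^1,\dots,\cZ^n$, and let $\ell$ be any Euclidean line bundle on $Y\setminus\cZ$. Let $m_j\ge1$ be integers such that $m_j$ is odd exactly when $\ell$ is non-trivial on the meridian of $\cZ^j$. Then every metric on $Y$ is a $C^{1/2}$-limit of metrics admitting a $\Z_2$-harmonic spinor $(\cZ,\ell,\Phi)$ with
\[
|\Phi|^{-1}(0)=\cZ,\qquad |\Phi|\asymp\dist(\cdot,\cZ^j)^{m_j/2}\quad\text{near }\cZ^j .
\]
\end{thm}

\begin{cor}\label{cor:link}
A link $\cZ\subset Y$ is the singular set of a smooth, non-degenerate $\Z_2$-harmonic spinor for some metric if and only if $[\cZ]=0$ in $H_1(Y;\Z_2)$.
\end{cor}

\begin{proof}
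In the exact sequence $H^1(Y\setminus\cZ;\Z_2)\to H^0(\cZ;\Z_2)\to H^2(Y;\Z_2)$, the first map is evaluation on meridians and the second sends $1$ to the Poincar\'e dual of $[\cZ]$. So a line bundle that is non-trivial on every meridian exists exactly when $[\cZ]=0$. In that case, apply Theorem \ref{thm:link} with all $m_j=1$.
\end{proof}

In particular, every knot in $S^3$ occurs. By contrast, a smooth zero set of a $\Z_2$-harmonic 1-form on an integral homology sphere is never a knot \cite{Haydys}. When $\ell$ is trivial, Theorem \ref{thm:link} produces ordinary harmonic spinors whose zero set is empty or is any given link. In dimension 3 this strengthens B\"ar's theorem that metrics with harmonic spinors exist \cite{BarHarmonic}.

The exponent $1/2$ is optimal for every manifold and every link. Let $\mathcal M(\cZ,\ell)$ be the set of metrics that admit a $\Z_2$-harmonic spinor of the form $(\cZ,\ell,\Phi)$.

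\begin{thm}\label{thm:sharp}
Give the space of smooth metrics on $Y$ the $C^\alpha$ topology.
\begin{enumerate}
\item[(a)] For every link $\cZ$ and every $\ell$, the set $\mathcal M(\cZ,\ell)$ is dense if $0\le\alpha\le1/2$, and nowhere dense if $\alpha>1/2$.
\item[(b)] If $\alpha>1/2$, then each metric of positive scalar curvature has a neighborhood in which no metric admits a $\Z_2$-harmonic spinor, with any singular set.
\end{enumerate}
\end{thm}

The constructions take place where the spinor is non-zero, and so avoid all analysis along $\cZ$. In that region a metric and a spinor determine a triple of 2-forms. The Dirac equation says that the triple is closed and satisfies one further scalar equation. The link between spinors and closed triples, or divergence-free frames, is known; see Salamon \cite{Salamon} and Lin \cite{Lin}. Gromov constructed such frames by convex integration \cite{Gromov}. We control their conformal class with the corrugations of Nash and Kuiper \cite{Nash,Kuiper}, using Bessel functions as in \cite{CDS}.

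The main step is to solve the scalar equation exactly. Its linearization at a flat frame has a cokernel, which we reach with the quadratic term. The same term appears in the eigenvalue expansion of Downes, Levitin and Vassiliev \cite{DLV}. Overcoming a linear obstruction by quadratic terms is also the idea of obstruction-free gluing in general relativity \cite{CR,MOT}. A deformation of amplitude $t$ at length scale $\delta$ has a quadratic effect of size $t^2/\delta$, and this is the source of the exponent $1/2$.

Section \ref{sec:frames} sets up the frame equations and solves the scalar one locally. Section \ref{sec:gluing} proves Theorem \ref{thm:ext}, and Section \ref{sec:apps} proves the other theorems.

\begin{rem}
We prove nothing new about 1-forms, about a non-zero perturbation fixed in advance, or about families of solutions. For a singular set that is not a link, Theorem \ref{thm:ext} requires a local solution as input, and we do not determine when one exists.
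\end{rem}

\section{Frames and Local Solvability}\label{sec:frames}

This section rewrites the Dirac equation in terms of frames and proves the implicit function theorem that will replace Nash--Moser theory.

\subsection{The Dirac Equation for a Frame}
We regard a spin structure as a double cover of the bundle of all oriented frames, so that it does not depend on the metric. A lift of a $g$-orthonormal frame $(E_1,E_2,E_3)$ identifies spinors with $\HH$-valued functions. Clifford multiplication by $E_a$ is then left multiplication by $q_a$, where $(q_1,q_2,q_3)=(i,j,k)$. In this trivialization
\begin{equation}\label{eq:dirac}
\D_g\psi=\sum_a q_aE_a\psi+\Big(\frac12\sum_a(\dv E_a)q_a-\frac\tau4\Big)\psi,
\qquad \tau=\sum_{\rm cyc}\langle[E_a,E_b],E_c\rangle .
\end{equation}
Indeed, the zeroth order term is $\frac14\sum\langle\nabla_{E_a}E_b,E_c\rangle q_aq_bq_c$. The terms with $a=b$ or $a=c$ give the divergences, and those with distinct indices give $\frac14\tau q_1q_2q_3=-\frac14\tau$.

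By a \emph{coframe} we mean a triple $e=(e^1,e^2,e^3)$ of 1-forms that is an oriented basis at each point. Set
\[
h(e)=\sum_ae^a\otimes e^a,\qquad F(e)=(e^2\wedge e^3,\ e^3\wedge e^1,\ e^1\wedge e^2).
\]
A nowhere-vanishing spinor $\Phi$ selects the unique lifted orthonormal frame in which it equals the real function $|\Phi|$. The \emph{coframe of $(g,\Phi)$} is $|\Phi|$ times the dual of this frame. It satisfies $h(e)=|\Phi|^2g$ and $|F(e)|_g=\sqrt3\,|\Phi|^2$. Conversely, a coframe $e$, a lift of its dual frame, and a positive function $u$ determine a pair $(g,\Phi)$ with coframe $e$, where $g=u^{-2}h(e)$ and $|\Phi|=u$.

\begin{lm}\label{lm:dict}
Let $e$ be the coframe of $(g,\Phi)$. Then $\D_g\Phi=0$ if and only if $dF(e)=0$ and $\sum_ae^a\wedge de^a=0$. Moreover,
\begin{equation}\label{eq:action}
\langle\D_g\Phi,\Phi\rangle\,\mathrm{vol}_g=\frac14\sum_ae^a\wedge de^a .
\end{equation}
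\end{lm}

\begin{proof}
Conformal covariance gives $\D_{u^2g}(u^{-1}\Phi)=u^{-2}\D_g\Phi$, and this rescaling changes neither $e$ nor the left side of \eqref{eq:action}. So we may assume $|\Phi|=1$. Apply \eqref{eq:dirac} with $\psi=1$, and use $dF_a=(\dv E_a)\mathrm{vol}$ and $\sum e^a\wedge de^a=-\tau\,\mathrm{vol}$.
\end{proof}

\begin{lm}\label{lm:flux}
Suppose $\Phi$ satisfies \eqref{eq:Z2} on a compact 3-manifold $N$, and $|\Phi|>0$ on $\del N$. If $e$ is its coframe, then $\int_{\del N}F(e)=0$ in $\R^3$.
\end{lm}

\begin{proof}
Let $\chi_\e=\chi(|\Phi|/\e)$, where $\chi$ is smooth, vanishes on $[0,1]$, and equals 1 on $[2,\infty)$. The form $\chi_\e F$ is smooth on $N$, and $dF=0$ on its support. For small $\e$, Stokes' theorem gives
\[
\Big|\int_{\del N}F\Big|=\Big|\int_Nd\chi_\e\wedge F\Big|\le C\e^{-1}\int_{0<|\Phi|\le2\e}|\nabla\Phi||\Phi|^2\le C\e\|\nabla\Phi\|_{L^2}.\qedhere
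\]
\end{proof}

In an oriented chart, write a triple of 2-forms as $F_a=\iota_{X_a}(dx^1\wedge dx^2\wedge dx^3)$, and let $X$ be the matrix with rows $X_a$. Then $F$ is closed when the rows are divergence-free, in which case we call $X$ \emph{divergence-free}. We call $F$ \emph{positive} if $\det X>0$. For $F=F(e)$ we have $X=\cof e$ and $e=(\det X)^{-1/2}\cof X$. Thus $e\mapsto F(e)$ is a bijection from coframes to positive triples, and we also write $h(F)$ for $h(e)$. Define
\begin{equation}\label{eq:T}
T(X)=\sum_{\rm cyc}(X_b\times X_c)\cdot\curl(X_b\times X_c)=-\sum_{\rm cyc}\det\big(X_b,X_c,[X_b,X_c]\big).
\end{equation}
Since $X_b\times X_c=(\det e)e^a$, this is the coordinate expression of the section
\[
T(F)=\Big(\sum_ae^a\wedge de^a\Big)\otimes(e^1\wedge e^2\wedge e^3)^{\otimes2}
\]
of $(\Lambda^3)^{\otimes 3}$. By Lemma \ref{lm:dict}, the Dirac equation becomes
\begin{equation}\label{eq:system}
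dF=0,\qquad T(F)=0 .
\end{equation}
In coordinates $T(X)=A(X)\del X$, where $A$ is a cubic polynomial and $\del X$ is the array of first derivatives.

\subsection{Expansion at the Flat Frame}
Write $T(I+y)=T_1(y)+\dots+T_4(y)$, with $T_k$ homogeneous of degree $k$. We have $\cof(I+y)=I+u+\cof y$ with $u=(\tr y)I-y^{\mathsf T}$. Therefore, summing over repeated indices,
\begin{equation}\label{eq:T12}
T_1(y)=-\epsilon_{ajk}\del_jy_{ka},\qquad T_2(y)=u_a\cdot\curl u_a+\epsilon_{ajk}\del_j(\cof y)_{ak}.
\end{equation}
Let $\Omega\subset\R^3$ be the open unit ball, and let $H^k_0$ consist of the elements of $H^k(\R^3)$ supported in $\overline\Omega$. For a compactly supported function $v$, let $\mu(v)=(\int v,\int xv)\in\R^4$.

\begin{lm}\label{lm:R}
There is a pseudodifferential operator $R$ of order $-1$, taking functions to divergence-free matrices, which maps $H_0^k$ boundedly to $H^{k+1}_0$ for all $k\ge0$. It satisfies $T_1(Rv)=v$ whenever $v\in H^0_0$ and $\mu(v)=0$.
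\end{lm}

\begin{proof}
We use the Bogovski\u\i\ operator $\mathcal B$ of the ball. It is a pseudodifferential operator of order $-1$ on $\R^3$, from functions to vector fields. It preserves the property of being supported in $\overline\Omega$, and $\dv\mathcal Bv=v$ when $\int v=0$ \cite[Sec. 3]{CM}. We multiply it on both sides by a cutoff equal to 1 near $\overline\Omega$, so that it can be composed with itself.

Let $w=\mathcal Bv$, and let $P$ be the matrix with rows $P_k=\mathcal Bw_k$. Put $\beta=P-\frac12(\tr P)I$, and define $Rv$ to have rows $\curl\beta_k$. By \eqref{eq:T12},
\[
T_1(Rv)=\del_k\del_n\beta_{kn}-\Delta\tr\beta=\del_k\del_nP_{kn},
\]
where $\Delta=\sum\del_j^2$. If $\mu(v)=0$, then $\dv w=v$ and $\int w_k=-\int x_kv=0$. Hence $\del_nP_{kn}=w_k$ and $T_1(Rv)=v$.
\end{proof}

The four remaining moments are produced by the quadratic term.

\begin{lm}\label{lm:bumps}
There are smooth divergence-free matrices $W_0,\dots,W_4$, with disjoint compact supports in $\Omega$ and with $T_1(W_j)=0$, such that the vectors $\mu_j=\mu(T_2(W_j))$ sum to zero and $\mu_1,\dots,\mu_4$ form a basis of $\R^4$.
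\end{lm}

\begin{proof}
For $\varphi,\psi\in C_c^\infty(\R^3)$, with subscripts denoting derivatives, let
\[
W=\begin{pmatrix}\varphi_{22}&-\varphi_{12}&0\\-\varphi_{12}&\varphi_{11}+\psi_{33}&-\psi_{23}\\0&-\psi_{23}&\psi_{22}\end{pmatrix}.
\]
This matrix is divergence-free and symmetric, so $T_1(W)=0$. We compute $\int T_2(W)$ from \eqref{eq:T12}. The cofactor term integrates to zero. The part $(\tr W)I$ of $u$ contributes nothing, because $\curl$ is formally self-adjoint and $\epsilon_{ajk}\del_jV_{ak}=0$ for every symmetric $V$. What remains is the sum of $\int V\cdot\curl V$ over the rows $V$ of $W$. The terms quadratic in $\varphi$ alone, or in $\psi$ alone, contain an odd number of derivatives and integrate to zero. Thus
\[
\int T_2(W)=2\int(-\varphi_{12},\varphi_{11},0)\cdot\curl(0,\psi_{33},-\psi_{23})=2\int\varphi\,\del_1\del_2\del_3\Delta\psi .
\]
Take $\psi\ne0$ and let $\varphi$ be a multiple of $\del_1\del_2\del_3\Delta\psi$. Then $\int T_2(W)$ can be any given $c\neq0$, and after a translation $\mu(T_2(W))=(c,0)$. The matrix $r^{-1}W((x-p)/r)$ has moments $c(1,p)$, and its support shrinks to $p$ as $r\to0$.

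Choose $W_1,\dots,W_4$ in this way, with $c=1$ and with $p$ running over the vertices of a regular tetrahedron in $\Omega$ centered at $0$. Choose $W_0$ with $c=-4$ and $p=0$.
\end{proof}

\subsection{An Implicit Function Theorem with Compact Support}

\begin{prop}\label{prop:local}
There are constants $c,C>0$ with the following property. Let $X$ be a smooth matrix field on $\overline\Omega$ and $f\in C^\infty_c(\Omega)$, with
\[
\eta:=\|X-I\|_{H^3(\Omega)}+\|f\|_{H^2}^{1/2}\le c .
\]
Then there is a smooth divergence-free $y$ on $\R^3$, supported in $\overline\Omega$, such that
\[
T(X+y)=T(X)+f,\qquad\|y\|_{H^3}\le C\eta .
\]
\end{prop}

\begin{proof}
\underline{Step 1: existence.} For $s\in\R^4$ let $W(s)=W_0+\sum_{j=1}^4s_jW_j$. For $v\in H_0^2\cap\ker\mu$, $t\in\R$ and $p\in H^3(\Omega)$, define
\[
\mathcal G(s,v;t,p)=t^{-2}\Big[T\big(I+tp+tW(s)+t^2Rv\big)-T(I+tp)\Big].
\]
The bracket is a polynomial in $t$. Its constant term is zero, and its linear term is $tT_1(W(s))=0$. Since $H^2(\Omega)$ is an algebra, $\mathcal G$ is a continuous polynomial map, also at $t=0$. It takes values in $H^2_0$, because each of its terms contains $W(s)$, $Rv$, or a first derivative of one of them. By Lemma \ref{lm:R} and the disjointness of the supports,
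\[
\mathcal G(s,v;0,0)=v+T_2(W_0)+\sum_{j=1}^4s_j^2\,T_2(W_j).
\]
This vanishes at $s=(1,1,1,1)$ and $v=-\sum_{j=0}^4T_2(W_j)$, which lies in $\ker\mu$ by Lemma \ref{lm:bumps}. The derivative there is $(\dot s,\dot v)\mapsto\dot v+2\sum\dot s_jT_2(W_j)$. It is an isomorphism onto $H_0^2$ because $\mu_1,\dots,\mu_4$ form a basis.

By the implicit function theorem there is $\kappa\in(0,1)$ such that $\mathcal G(s,v;t,p)=f'$ has a uniformly bounded solution $(s,v)$ whenever $|t|,\|p\|_{H^3},\|f'\|_{H^2}\le\kappa$. We may assume $\eta>0$. Take $c\le\kappa^2$, and put $t=\eta/\kappa$, $p=(X-I)/t$ and $f'=f/t^2$. Then $y=tW(s)+t^2Rv\in H^3_0$ satisfies the equation and the estimate.

\underline{Step 2: smoothness.} Write $y=W+Rw$ with $W=tW(s)$ and $w=t^2v$. Let $Q=\del R$, an operator of order zero, and let $a=A(X+y)-A(I)$. Since $A(I)Qw=T_1(Rw)=w$, the equation reads
\[
(1+aQ)w=G,\qquad G:=f-A(X+y)\del W-\big(A(X+y)-A(X)\big)\del X .
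\]
Sobolev embedding gives $\|a\|_{C^1(\overline\Omega)}\le C\eta$. After decreasing $c$, a Neumann series therefore inverts $1+aQ$ on both $H^0_0$ and $H^1_0$.

Suppose $w\in H^k_0$ for some $k\ge2$. Then $a\in H^{k+1}(\Omega)$ and $G\in H^{k+1}_0$. For $|\gamma|=k$,
\[
(1+aQ)\del^\gamma w=\del^\gamma G-[\del^\gamma,a]Qw-a[\del^\gamma,Q]w .
\]
Each term on the right lies in $H_0^1$. For the second, this follows from Sobolev multiplication, as $\del a$ and $Qw$ lie in $H^k$. For the third, it holds because $[\del^\gamma,Q]$ has order $k-1$. Hence $\del^\gamma w\in H^1_0$, so $w\in H_0^{k+1}$. By induction $w$ and $y$ are smooth on $\R^3$.
\end{proof}

\section{Gluing Analysis}\label{sec:gluing}

In this section $M$ is a compact, connected, oriented 3-manifold whose boundary may be empty. For positive triples on $M$, write $F\sim F'$ if they are homotopic through positive triples that are fixed near $\del M$. We solve the two equations of \eqref{eq:system} in turn. Section \ref{sec:corr} makes $F$ closed while almost preserving the conformal class of $h(F)$. Section \ref{sec:scalar} then removes $T(F)$ by a small closed correction.

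\subsection{Corrugations}\label{sec:corr}

\begin{lm}\label{lm:corr}
Let $F$ be a positive triple, let $x$ be a function without critical points on an open subset $U$ of the interior of $M$, and let $a\in C_c^\infty(U)$. For each $\e>0$ there is $\beta\in\Omega^1_c(U;\R^3)$ with $F+d\beta\sim F$ and
\[
\|h(F+d\beta)-h(F)-a^2dx^2\|_{C^{1/2}}<\e .
\]
\end{lm}

\begin{proof}
Let $J_0(t)=\frac1{2\pi}\int_0^{2\pi}\cos(t\sin s)\,ds$ be the Bessel function, with first positive zero $j_0$. It is even, equals $1-t^2/4+O(t^4)$, and has negative derivative on $(0,j_0)$. So $t\mapsto\operatorname{sgn}(t)(J_0(t)^{-2}-1)^{1/2}$ is a diffeomorphism $(-j_0,j_0)\to\R$. Its inverse $\vartheta$ satisfies $\vartheta(0)=0$ and $\sqrt{1+b^2}\,J_0(\vartheta(b))=1$.

Let $F=F(e)$ and $h=h(e)$. On $U$, put $\theta=dx/|dx|_h$ and $b=a|dx|_h$. Write $e=\nu\theta+e^\perp$, where $\nu:U\to S^2$ is defined by $\theta=\langle\nu,e\rangle$, so that $e^\perp$ takes values in $\nu^\perp$. Let $\Rot(t)$ be rotation about $\nu$ through the angle $t$. For $s\in\R/2\pi\Z$, define the coframe
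\[
e_s=\sqrt{1+b^2}\,\nu\theta+\Rot(\vartheta(b)\sin s)\,e^\perp .
\]
It equals $e$ where $a=0$, and $h(e_s)=h+a^2dx^2$ for every $s$. We have $F(e)=\frac12e^\perp\times e^\perp+\theta\wedge(\nu\times e^\perp)$, and the first term is unchanged by rotating $e^\perp$ about $\nu$. Hence
\[
F(e_s)-F=\theta\wedge\Big(\nu\times\big[\sqrt{1+b^2}\,\Rot(\vartheta(b)\sin s)-1\big]e^\perp\Big).
\]
On $\nu^\perp$, the mean over $s$ of the rotation is multiplication by $J_0(\vartheta(b))$, so the square bracket has mean zero. Integrating it in $s$ gives $F(e_s)-F=dx\wedge\del_s\Gamma_s$, where $\Gamma_s$ is a smooth periodic family of $\R^3$-valued 1-forms supported in $\supp a$.

Let $\beta=\lambda^{-1}\Gamma_s|_{s=\lambda x}$. Then
\[
F+d\beta=\big(F(e_s)+\lambda^{-1}d\Gamma_s\big)\big|_{s=\lambda x},
\]
where $d\Gamma_s$ is taken at fixed $s$. For large $\lambda$ this is positive. Scaling the last term to zero and then scaling $a$ to zero shows that $F+d\beta\sim F$. The error in $h$ at a point $p$ is $\lambda^{-1}k(p,\lambda x(p),\lambda^{-1})$, with $k$ smooth and periodic in its second argument. It is $O(\lambda^{-1})$ in $C^0$ and $O(1)$ in $C^1$, hence $O(\lambda^{-1/2})$ in $C^{1/2}$.
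\end{proof}

\begin{lm}\label{lm:stretch}
Let $F$ be a positive triple, $q$ a metric on $M$, and $\chi$ a smooth function vanishing near $\del M$. There is $\beta$, vanishing near $\del M$, such that $F+d\beta\sim F$ and $h(F+d\beta)$ is arbitrarily $C^{1/2}$-close to $h(F)+\chi^2q$.
\end{lm}

\begin{proof}
Near any point we can write $q=\sum_{j=1}^6c_j\,dx_j^2$, with $c_j$ smooth and positive and $x_j$ linear functions in a chart. For example, if the coordinates $\xi_i$ are $q$-orthonormal at the point, take the six functions $\xi_i\pm\xi_k$ with $i<k$. A finite partition of unity of the form $\sum\zeta_i^2=1$ then expresses $\chi^2q$ as a finite sum of tensors $a^2dx^2$ as in Lemma \ref{lm:corr}. Apply that lemma to each in succession. The errors add.
\end{proof}

\begin{prop}\label{prop:closed}
Let $F_0$ be a positive triple that is closed near $\del M$, with $\int_{\del M}F_0=0$. There is a smooth function $\rho\ge1$, equal to 1 near $\del M$, such that for each $\e>0$ some closed triple $F\sim F_0$ satisfies $\|h(F)-\rho h(F_0)\|_{C^{1/2}}<\e$.
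\end{prop}

\begin{proof}
Let $h_0=h(F_0)$. The form $dF_0$ has integral zero and compact support in the interior of $M$, which is connected. So $dF_0=dE$ for a triple $E$ vanishing near $\del M$.

Fix $L>\sup|E|_{h_0}$. Apply Lemma \ref{lm:stretch} with $q=Lh_0$ and a cutoff equal to 1 on $\supp E$. This gives $F_1=F_0+d\beta\sim F_0$ with $h(F_1)\ge Lh_0$ on $\supp E$. Then $|E|_{h(F_1)}<1$, so $F_1-sE$ is positive for $0\le s\le1$. Thus $F_2=F_1-E$ is closed and $F_2\sim F_0$.

Next choose $\chi$ vanishing near $\del M$ and equal to 1 on $\supp(F_2-F_0)$. Choose $L'>0$ so that $q=(L'+1)h_0-h(F_2)$ is positive definite. At each point either $\chi=1$ or $h(F_2)=h_0$, and in both cases
\[
h(F_2)+\chi^2q=(1+L'\chi^2)h_0 .
\]
Set $\rho=1+L'\chi^2$ and apply Lemma \ref{lm:stretch} to $F_2$.
\end{proof}

\subsection{Removing the Scalar Error}\label{sec:scalar}
At a small enough scale, every frame and every error term satisfy the hypothesis of Proposition \ref{prop:local}. We first use this at a single scale $\delta$.

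\begin{lm}\label{lm:scale}
For each $\Lambda\ge1$ there is a constant $C_\Lambda$ with the following property. Let $P\subset\R^3$ be compact, and let $X$ be a smooth matrix field near $P$ such that $X$ and $X^{-1}$ have operator norm at most $\Lambda$ on $P$. Let $f\in C_c^\infty(\operatorname{int}P)$. Then for all sufficiently small $\delta>0$, depending on $X$ and $f$, there is a divergence-free $y\in C_c^\infty(\operatorname{int}P)$ with
\[
T(X+y)=T(X)+f,\qquad |y|+\delta|\nabla y|\le C_\Lambda(\delta\sup|f|)^{1/2}.
\]
\end{lm}

\begin{proof}
Assume $f\ne0$, and put $\sigma=(\delta\sup|f|)^{1/2}$. Constants written $C$ depend only on $\Lambda$. Fix $\zeta\in C_c^\infty(B_2(0))$ with $\sum_{n\in\Z^3}\zeta(x-n)=1$, and let $f_n(x)=\zeta(x/\delta-n)f(x)$. We consider only the finitely many $n$ with $f_n\ne0$.

Let $L_n=X(\delta n)^{\mathsf T}$ and $\phi_n(\xi)=\delta n+3\Lambda\delta L_n\xi$. The ellipsoid $\Omega_n=\phi_n(\Omega)$ lies between the balls of radii $3\delta$ and $3\Lambda^2\delta$ about $\delta n$. So it contains $\supp f_n$, and for small $\delta$ its closure lies in $\operatorname{int}P$. For a matrix field $V$, let $\widetilde V$ have rows $L_n^{-1}(V_a\circ\phi_n)$. This operation and its inverse preserve divergence-free fields. The second formula in \eqref{eq:T} gives
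\[
T(\widetilde V)=\frac{3\Lambda\delta}{\det L_n}\,T(V)\circ\phi_n .
\]
Accordingly, let $\widetilde f_n=(3\Lambda\delta/\det L_n)f_n\circ\phi_n$. Each derivative in $\xi$ gains a factor of order $\delta$. Since $\widetilde X(0)=I$ and $\delta/\sigma\to0$, for small $\delta$ and all $n$ we have
\begin{equation}\label{eq:rescaled}
\|\widetilde X-I\|_{H^3(\Omega)}\le\sigma,\qquad\|\widetilde f_n\|_{H^2}\le C\sigma^2 .
\end{equation}
We measure corrections in the norm
\[
\|y\|_\delta=\sup_{x\in\R^3}\sum_{k=0}^3\delta^{k-3/2}\|\nabla^ky\|_{L^2(B_\delta(x))}.
\]
Both $\|\widetilde y\|_{H^3(\Omega)}$ and $\sup(|y|+\delta|\nabla y|)$ are at most $C\|y\|_\delta$.

Fix an integer $r>6\Lambda^2$, and sort the indices $n$ into the $r^3$ classes modulo $r$. Within a class, the closed ellipsoids are disjoint. We treat one class at a time. Suppose the classes treated so far have produced a correction $y$ with $\|y\|_\delta\le C\sigma$, starting from $y=0$. By \eqref{eq:rescaled}, for small $\delta$ Proposition \ref{prop:local} applies to $(\widetilde X+\widetilde y,\widetilde f_n)$ for each $n$ in the next class, with $\eta\le C\sigma$. Transfer the solutions back to the $\overline\Omega_n$ and add them to $y$. Their supports are disjoint, so $T$ increases by exactly the sum of these $f_n$. A ball of radius $\delta$ meets a bounded number of ellipsoids, so the new correction again has norm at most $C\sigma$, with a larger $C$. The number of classes depends only on $\Lambda$, and the lemma follows.
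\end{proof}

This correction is bounded in $C^{1/2}$, but the bound does not tend to zero with $\delta$. To reach the endpoint exponent we divide $f$ among many scales.

\begin{prop}\label{prop:scalar}
Let $F$ be a positive triple on $M$, and $f$ a smooth section of $(\Lambda^3)^{\otimes3}$ vanishing near $\del M$. For each $\e>0$ there is a smooth closed triple $y$, vanishing near $\del M$, with $F+y\sim F$ and
\[
T(F+y)=T(F)+f,\qquad\|y\|_{C^{1/2}}<\e .
\]
\end{prop}

\begin{proof}
Split $f$ by a partition of unity and treat the pieces in succession. We may then assume that $f$ is supported in the interior of a compact subset $P$ of an interior chart. Choose $\Lambda$ strictly greater than the norms of $X$ and $X^{-1}$ on $P$. For an integer $m$, put $\eta_m=C_\Lambda(\sup|f|/m)^{1/2}$.

Apply Lemma \ref{lm:scale} $m$ times, each time with right-hand side $f/m$, at scales satisfying $\delta_1\le1$ and $\delta_{j+1}\le\delta_j/4$. The corrections obey
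\[
|y_j|\le\eta_m\delta_j^{1/2},\qquad|\nabla y_j|\le\eta_m\delta_j^{-1/2}.
\]
All partial sums are at most $2\eta_m$ in size. So for large $m$ the bound $\Lambda$ remains valid at every stage, and $y=\sum y_j$ satisfies $F+y\sim F$. For $d=|x-x'|$,
\[
|y(x)-y(x')|\le\eta_m\Big(\sum_{\delta_j\le d}2\delta_j^{1/2}+\sum_{\delta_j>d}d\,\delta_j^{-1/2}\Big)\le6\eta_m\,d^{1/2}.
\]
Since $\eta_m\to0$, this proves the proposition.
\end{proof}

\subsection{The Extension Theorem}

\begin{thm}\label{thm:h}
Let $M$ carry a spin structure, a metric $g_0$, and a nowhere-vanishing spinor $\Phi_0$ that is harmonic near $\del M$. Let $F_0=F(e_0)$, where $e_0$ is the coframe of $(g_0,\Phi_0)$. A pair $(g,\Phi)$ with $\D_g\Phi=0$ on $M$ and $(g,\Phi)=(g_0,\Phi_0)$ near $\del M$ exists if and only if $\int_{\del M}F_0=0$. In that case $\Phi$ can be chosen nowhere-vanishing, with triple $F\sim F_0$, and $g$ can be chosen arbitrarily $C^{1/2}$-close to $g_0$.
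\end{thm}

\begin{proof}
Necessity is Lemma \ref{lm:flux}. For sufficiency, take $\rho$ and a closed triple $F'\sim F_0$ from Proposition \ref{prop:closed}. By Lemma \ref{lm:dict}, $T(F')$ vanishes near $\del M$. Proposition \ref{prop:scalar} with $f=-T(F')$ gives a solution $F=F'+y\sim F_0$ of \eqref{eq:system}.

The homotopy from $F_0$ to $F$ carries along the lift to the spin structure determined by $\Phi_0$. This lift, the coframe of $F$, and the function $u=\rho^{1/2}|\Phi_0|$ define a pair $(g,\Phi)$. It equals $(g_0,\Phi_0)$ near $\del M$, and $\Phi$ is harmonic by Lemma \ref{lm:dict}. Finally,
\[
g-g_0=u^{-2}\big(h(F')-\rho h(F_0)\big)+u^{-2}\big(h(F'+y)-h(F')\big).
\]
The function $u$ is fixed first. The choice of $F'$ then makes the first term small in $C^{1/2}$. The choice of $y$ makes the second small, since composition with the smooth map $h$ is continuous on $C^{1/2}$.
\end{proof}

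\begin{proof}[Proof of Theorem \ref{thm:ext}]
Let $M=Y\setminus\operatorname{int}N$, with the spin structure $\mathfrak s\otimes\ell$. Its spinor bundle has rank $4>\dim M$, so $\Phi_0$ extends from a thin collar of $\del M$ to a nowhere-vanishing section over $M$. Lemma \ref{lm:flux}, applied on $N$, gives $\int_{\del M}F_0=0$. Apply Theorem \ref{thm:h}, and extend the result by $(g_0,\Phi_0)$ over $N$.
\end{proof}

\section{Examples and Applications}\label{sec:apps}

\subsection{Connected Sums and Torus Sums}\label{sec:sums}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Suppose first that each $\Phi_i$ has no zeros on $\del U_i$. Let $N=(Y_1\setminus U_1)\sqcup(Y_2\setminus U_2)\subset Y$. Its complement is the neck, which is connected. Let $g_0$ be any metric equal to $g_i$ near $Y_i\setminus U_i$, and let $\Phi_0=a_i\Phi_i$ there. Theorem \ref{thm:ext} gives all the assertions.

In general we use B\"ar's theorem \cite{BarNodal}: on a connected $n$-manifold, a non-trivial solution of a Dirac equation with smooth zeroth order term has a zero set of Hausdorff dimension at most $n-2$. If $K_i$ is a point, choose a point $K_i'\in U_i$ where $\Phi_i\ne0$. If $K_i$ is a knot, the zeros of $\Phi_i$ in $U_i\cong S^1\times D^2$ project to a null set in $D^2$, so some parallel copy $K_i'$ of $K_i$ avoids them. Let $U_i'\Subset U_i$ be a tubular neighborhood of $K'_i$ with no zeros in its closure. An isotopy supported in $U_i$ moves the neighborhood removed in forming $Y$ to a concentric one inside $U_i'$. So $Y$ can be formed using the $U_i'$, and the first case applies.
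\end{proof}

We also justify Remark \ref{rem:B}, by a device used in \cite{DW}. Suppose that $\Phi_i$ is harmonic for $\nabla+B_i$, with $B_i\in\Omega^1(\mathfrak{so}(S))$. As above, we may assume it has no zeros on $\del U_i$. Extend the metrics and perturbations over the neck in any way, and extend the $a_i\Phi_i$ to a section $\Phi$ with no zeros there. The error in the Dirac equation has compact support in the neck. Add to the connection an $\operatorname{Im}\HH$-valued 1-form $b$, acting by right multiplication. In the frame where $\Phi=|\Phi|$, this changes the error by $|\Phi|\sum q_ab(E_a)$. This linear map of $b$ is onto $\HH$, so a smooth $b$ supported in the neck cancels the error.

\subsection{Prescribed Singular Sets}

\begin{proof}[Proof of Theorem \ref{thm:link}]
Fix a metric $g_0$. Along each component $\cZ^j$, arclength and an oriented orthonormal normal framing give exponential coordinates $(t,z)\in(\R/L_j\Z)\times\C$ for small $|z|$. In them $g_0=dt^2+|dz|^2+O(|z|)$. Interpolate with a cutoff to obtain a metric $g_1$ that equals $dt^2+|dz|^2$ for $|z|\le\delta$ and equals $g_0$ for $|z|\ge2\delta$. The change is $O(\delta)$ in $C^0$ and $O(1)$ in $C^1$, hence $O(\delta^{1/2})$ in $C^{1/2}$.

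In the coordinate frame on the flat tube, sections of $S\otimes\ell$ are multivalued $\C^2$-valued functions. They have monodromy $(-1)^{m_j}$ around the meridian, and some sign $\sigma_j$ under $t\mapsto t+L_j$. The Dirac operator is a constant multiple of
\[
\begin{pmatrix}\del_t&2\del_z\\2\del_{\bar z}&-\del_t\end{pmatrix}.
\]
Put $\nu=m_j/2$, and choose a real $k\ne0$ with $e^{ikL_j}=\sigma_j$. The entire function
\[
u(s)=\sum_{n\ge0}\frac{(k^2s/4)^n}{n!\,(\nu+1)\cdots(\nu+n)}
\]
solves $su''+(\nu+1)u'=k^2u/4$. It follows by substitution that
\[
\Phi_0=e^{ikt}z^\nu\begin{pmatrix}u(|z|^2)\\[2pt] \frac{2}{ik}\,z\,u'(|z|^2)\end{pmatrix}
\]
is harmonic, and it has the required monodromy. Since $u\ge1$ on $[0,\infty)$, we have $|\Phi_0|\asymp|z|^\nu$ on the tube. Also $|\nabla\Phi_0|=O(|z|^{\nu-1})$ is square integrable.

Let $N$ be the union of the tubes $|z|\le\delta/2$. Its complement is connected, so Theorem \ref{thm:ext} applies to $(g_1,\Phi_0)$.
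\end{proof}

\subsection{Rigidity Above the Exponent $1/2$}
The zeroth order term of $\D_g$ is unbounded on every $C^\alpha$-neighborhood of a metric when $\alpha<1$. For $\alpha>1/2$, it can be removed by a change of trivialization that does not depend on the singular set.

\begin{lm}\label{lm:gauge}
Let $g_0$ be a metric on $Y$, and let $1/2<\alpha<1$ and $\e>0$. For every metric $g$ sufficiently $C^\alpha$-close to $g_0$, there is a smooth real-linear bundle isomorphism $G:S_{g_0}\to S_g$ such that
\[
|\D_{g_0}\Phi|\le|\D_g(G\Phi)|+\e\big(|\nabla\Phi|+|\Phi|\big)
\]
pointwise, for every local section $\Phi$ of $S_{g_0}$. Here $\nabla$ is the connection of $g_0$. The same inequality holds after twisting by any $\ell$.
\end{lm}

\begin{proof}
Let $C^{\alpha-1}$ denote the H\"older--Zygmund space $B^{\alpha-1}_{\infty,\infty}$. We use two standard facts. Multiplication $C^\alpha\times C^{\alpha-1}\to C^{\alpha-1}$ is bounded, because $2\alpha-1>0$ \cite[Thms. 2.82, 2.85]{BCD}. A pseudodifferential operator of order $-1$ on $Y$ is bounded from $C^{\alpha-1}$ to $C^\alpha$ \cite[Ch. 13, Sec. 8]{Taylor}.

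Fix a global lifted frame for $g_0$. Applying the Gram--Schmidt process to it identifies each $S_g$ isometrically with the trivial bundle $\HH$. In \eqref{eq:dirac}, the leading coefficients are then of the form $c(x,g)$ with $c$ smooth. The zeroth order coefficient is a sum of terms $c(x,g)$ and $c(x,g)\del g$. By the first fact, $\D_g:C^\alpha\to C^{\alpha-1}$ depends continuously, in operator norm, on $g\in C^\alpha$.

Choose a real $\lambda$ that is not an eigenvalue of the untwisted operator $\D_{g_0}$. By the second fact, $\D_{g_0}-\lambda:C^\alpha\to C^{\alpha-1}$ is invertible, and hence so is $\D_g-\lambda$ for $g$ near $g_0$. For each constant section $q\in\{1,i,j,k\}$, put
\[
\psi_q=(\D_g-\lambda)^{-1}(\D_{g_0}-\lambda)q .
\]
These sections are smooth by elliptic regularity, and $\psi_q\to q$ uniformly as $g\to g_0$ in $C^\alpha$. Write $\Phi=\sum u_qq$ with $u_q$ real, and define $G\Phi=\sum u_q\psi_q$. With $\gamma$ denoting Clifford multiplication,
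\[
\D_g(G\Phi)-\D_{g_0}\Phi=\sum_q\Big(\gamma_g(du_q)\psi_q-\gamma_{g_0}(du_q)q+\lambda u_q(\psi_q-q)\Big).
\]
The coefficients of $du_q$ and $u_q$ on the right tend to zero uniformly, which gives the inequality. It is local and $G$ is real-linear, so it persists after twisting.
\end{proof}

Let $H=H(\cZ,\ell)$ be the $H^1$-closure of the smooth sections of $S\otimes\ell$ with compact support in $Y\setminus\cZ$. Every $\Z_2$-harmonic spinor lies in $H$. Indeed, with $\chi_\e$ as in Lemma \ref{lm:flux}, $\nabla(\chi_\e\Phi-\Phi)$ is bounded by $C|\nabla\Phi|$ and supported where $|\Phi|\le2\e$, while $\nabla\Phi=0$ almost everywhere on $\{\Phi=0\}$.

The operator $\D_g$ is symmetric on $H$, and the Lichnerowicz formula gives
\begin{equation}\label{eq:lich}
\|\D_g\Phi\|_{L^2}^2=\|\nabla\Phi\|_{L^2}^2+\frac14\int\mathrm{scal}_g\,|\Phi|^2,\qquad\Phi\in H .
\end{equation}
The inclusion $H\subset L^2$ is compact: Rellich's theorem applies away from $\cZ$, and the bound $\|\Phi\|_{L^6}\le C\|\Phi\|_{H^1}$ from the Kato and Sobolev inequalities prevents concentration near $\cZ$. So $\D_g:H\to L^2$ has finite-dimensional kernel and is bounded below on a complement of it. In particular, $\dim\ker\D_g$ is upper semicontinuous in the $C^\infty$ topology.

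For $\cZ=\emptyset$ the next lemma is due to Maier \cite{Maier}, and our proof adapts the first variation argument used there.

\begin{lm}\label{lm:generic}
If $Y\setminus\cZ$ is connected, then the metrics for which $\D_g$ is injective on $H(\cZ,\ell)$ are $C^\infty$-dense.
\end{lm}

\begin{proof}
If not, then by semicontinuity $\dim\ker\D_g$ is a positive constant on some non-empty open set of metrics. Choose $g$ in this set whose Cotton tensor is non-zero at some point of $Y\setminus\cZ$, and choose $\Phi\ne0$ in $\ker\D_g$. By unique continuation, there is a ball $U\subset Y\setminus\cZ$ on which neither $\Phi$ nor the Cotton tensor vanishes.

Let $e$ be the coframe of $(g,\Phi)$ on $U$, and let $\dot e\in\Omega_c^1(U;\R^3)$ be arbitrary. For small $s$, put $e_s=e+s\dot e$. Let $g_s=|\Phi|^{-2}h(e_s)$ on $U$, and $g_s=g$ elsewhere. Identify the spinor bundles using these coframes, so that $(g_s,\Phi)$ has coframe $e_s$.

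For small $s$, the operators $\D_{g_s}$ are uniformly bounded below on $(\ker\D_g)^\perp\subset H$. So the projection $\ker\D_{g_s}\to\ker\D_g$ is injective, and hence bijective. The preimage $\Phi_s$ of $\Phi$ satisfies $\|\Phi_s-\Phi\|_{H^1}\le C\|\D_{g_s}\Phi\|_{L^2}=O(s)$. By \eqref{eq:action} and symmetry,
\[
\frac14\int_U\sum_ae_s^a\wedge de_s^a=\int\langle\D_{g_s}\Phi,\Phi\rangle\,\mathrm{vol}_{g_s}=\int\big\langle\D_{g_s}(\Phi-\Phi_s),\Phi-\Phi_s\big\rangle\,\mathrm{vol}_{g_s}=O(s^2).
\]
Differentiating at $s=0$ gives $\int\sum\dot e^a\wedge de^a=0$. Since $\dot e$ is arbitrary, $de=0$ on $U$. Thus $|\Phi|^2g=h(e)$ is flat on $U$, which contradicts the non-vanishing of the Cotton tensor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Density for $\alpha\le1/2$ follows from Theorem \ref{thm:link}. Now let $1/2<\alpha<1$, and suppose that a metric $g_0$ satisfies
\begin{equation}\label{eq:coercive}
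\|\nabla\Phi\|_{L^2}+\|\Phi\|_{L^2}\le C_0\|\D_{g_0}\Phi\|_{L^2}\qquad\text{for all }\Phi\in H(\cZ,\ell).
\end{equation}
Lemma \ref{lm:gauge} with $\e=1/(2C_0)$ shows that $\D_g$ is injective on $H(\cZ,\ell)$ for all $g$ in a $C^\alpha$-neighborhood of $g_0$. This neighborhood depends on $(\cZ,\ell)$ only through $C_0$. It is also a neighborhood for every larger exponent, so we may now take any $\alpha>1/2$.

For (a), the estimate \eqref{eq:coercive} holds for some $C_0$ whenever $\D_{g_0}$ is injective on $H(\cZ,\ell)$. So these metrics form a $C^\alpha$-open set. It is dense by Lemma \ref{lm:generic}, and it is disjoint from $\mathcal M(\cZ,\ell)$.

For (b), if $\mathrm{scal}_{g_0}>0$, then \eqref{eq:lich} gives \eqref{eq:coercive} with a single constant $C_0$ for all $(\cZ,\ell)$.
\end{proof}

\end{document}
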